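\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\CR}{\operatorname{CR}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\bB}{\mathbf B}
\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title[Hyperbolicity far from homoclinic bifurcations]{Hyperbolicity far from homoclinic tangencies and heterodimensional cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $C^1$ diffeomorphism of a closed manifold, of any dimension, is approximated either by Axiom A diffeomorphisms without cycles, or by diffeomorphisms with a homoclinic tangency or a heterodimensional cycle. This is the density conjecture of Palis in the $C^1$ topology. We first show that, generically and far from these bifurcations, all homoclinic classes are hyperbolic. Then we remove the aperiodic classes by a perturbation along their neutral center direction. In particular, far from homoclinic bifurcations, an open and dense set of diffeomorphisms has finitely many ergodic measures of maximal entropy, all carried by basic sets.
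\end{abstract}

\maketitle

\section{Introduction}

An Axiom A diffeomorphism has finitely many ergodic measures of maximal entropy, each one carried by a basic set \cite{Bo}. S. Newhouse and L.-S. Young \cite{NY} asked whether generic diffeomorphisms behave in the same way. For accessible partially hyperbolic systems with circle center leaves, F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Tahzibi and R. Ures \cite{RRTU} found two alternatives: either the center is neutral and the system is rigid, or there are maximizing measures with center exponents of both signs. The first alternative is fragile, and in the second one different indices coexist.

Behind both works lies the problem of knowing what can persistently prevent hyperbolicity. Two mechanisms are known. A \emph{homoclinic tangency} is a non-transverse intersection between the stable and unstable manifolds of a hyperbolic periodic orbit. A \emph{heterodimensional cycle} consists of two hyperbolic periodic orbits of different indices such that the unstable manifold of each meets the stable manifold of the other. J. Palis conjectured that there is no other mechanism \cite{Pa}.

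Let us recall the previous progress, all of it in the $C^1$ topology. E. Pujals and M. Sambarino \cite{PS} proved the conjecture for surfaces. In higher dimension, L. Wen \cite{W2} and S. Crovisier \cite{C2,C3} developed the partially hyperbolic theory of generic diffeomorphisms far from the two bifurcations. Crovisier and Pujals \cite{CP} then proved that these diffeomorphisms are \emph{essentially} hyperbolic: finitely many hyperbolic attractors attract an open and dense set. Their theorem leaves open the possibility of non-hyperbolic homoclinic classes of saddle type, with one or two center directions, and of aperiodic classes. We deal with both.

\begin{theorem}\label{main}
Let $M$ be a closed manifold. Every $f\in\diff^1(M)$ is a $C^1$ limit of diffeomorphisms that either satisfy Axiom A and the no-cycle condition, or have a homoclinic tangency, or have a heterodimensional cycle.
\end{theorem}

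Let $\cO$ be the open set of diffeomorphisms that are not limits of diffeomorphisms with a tangency or a heterodimensional cycle. Theorem \ref{main} follows from the next two results.

\begin{theorem}\label{homoclinic}
For a generic $f\in\cO$, every homoclinic class is hyperbolic.
\end{theorem}

\begin{theorem}\label{aperiodic}
Let $A$ be a compact invariant set of $f\in\diff^1(M)$ without periodic points. Assume that $A$ has a partially hyperbolic splitting $E^s\oplus E^c\oplus E^u$ with $\dim E^c=1$, and that every invariant measure on $A$ has zero center exponent. Given a neighborhood $\cU$ of $f$, there is a neighborhood $V$ of $A$ with the following property.

Let $\Lambda\subset V$ be compact and invariant, and let $W$ be a neighborhood of $\Lambda$. Then there are a neighborhood $W_0$ of $\Lambda$ and diffeomorphisms $g\in\cU$, arbitrarily $C^0$-close to $f$ and equal to $f$ outside $W$, such that every compact $g$-invariant subset of $W_0$ on which $g$ is chain recurrent is hyperbolic.
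\end{theorem}

For the question of Newhouse and Young we get the following.

\begin{corollary}\label{mme}
On an open and dense subset of $\cO$, the topological entropy is locally constant, the number of ergodic measures of maximal entropy is finite and locally constant, and each of these measures is the Bowen measure of a basic set.
\end{corollary}

The proof of Theorem \ref{homoclinic} starts where \cite{CP} stops. A non-hyperbolic class contains two points on the same strong stable (or strong unstable) manifold, and a cycle can be created if one of them is periodic. In general both are recurrent, so that a perturbation which moves one also moves the other. We do not follow these two points. We choose instead, among all pairs of homoclinic points in almost the same position, one that leaves a fixed periodic orbit as early as possible. Minimality frees a small box from the past of one of the points. Domination, applied to each return to the box, allows us to free it from the future as well. Hayashi's connecting lemma \cite{H} then applies. The last step, from a strong connection and a weak periodic orbit to a cycle, is the one used in \cite{CP}.

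Theorem \ref{aperiodic} has precedents in the Axiom A diffeomorphisms that C. Bonatti and N. Guelman \cite{BG} derived from Anosov flows, and in Y. Shi's perturbations of nilmanifold automorphisms \cite{Sh}. Those constructions use Birkhoff sections, and ours uses topological towers, as in \cite{BC1,Gu}. In both theorems we spread a large perturbation over many iterates, an idea that goes back to Pugh's closing lemma.

Section \ref{prelim} states the results that we quote. Sections \ref{forbidden}, \ref{pair} and \ref{returns} contain the proof of Theorem \ref{homoclinic}, and Section \ref{neutral} that of Theorem \ref{aperiodic}. Theorem \ref{main} and Corollary \ref{mme} are deduced in Section \ref{conclusion}. We close with some questions in Section \ref{questions}.

\section{Dynamic preliminaries}\label{prelim}

\subsection{Chain recurrence}
The chain recurrent set $\CR(f)$ varies upper semicontinuously with $f$ in the $C^0$ topology, and the restriction of $f$ to it is chain recurrent. Every chain recurrence class has arbitrarily small neighborhoods in $\CR(f)$ that are open, closed and invariant. The set $\CR(f)$ is hyperbolic if and only if $f$ satisfies Axiom A and the no-cycle condition. We allow the dimensions of invariant bundles to be only locally constant.

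For a generic $f$ all periodic orbits are hyperbolic, and a class that contains a periodic orbit is the homoclinic class of this orbit \cite{BC1}. The remaining classes are called \emph{aperiodic}.

\subsection{Far from homoclinic bifurcations}
Let $E^{cs}\oplus E^{cu}$ be a dominated splitting over a compact invariant set. It is \emph{thin trapped} if there are continuous families of $C^1$ discs $W^{cs}_x$, $W^{cu}_x$, centered at $x$ and tangent there to $E^{cs}_x$, $E^{cu}_x$, as small and as nearly flat as we wish, such that
\[
f(\overline{W^{cs}_x})\subset W^{cs}_{f(x)},\qquad f^{-1}(\overline{W^{cu}_x})\subset W^{cu}_{f^{-1}(x)} .
\]
These discs are called \emph{plaques}.

\begin{theorem}[Crovisier \cite{C3}, Crovisier--Pujals {\cite[Section 2]{CP}}]\label{structure}
A generic $f\in\cO$ has the following properties.
\begin{enumerate}
\item Every aperiodic class has a partially hyperbolic splitting with one-dimensional center, and all its invariant measures have zero center exponent.
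\item Every homoclinic class $H$ has a thin trapped dominated splitting $E^{cs}\oplus E^{cu}$, and all its periodic points have stable dimension $\dim E^{cs}$.
\item If $E^{cs}$ is not uniformly contracted, it has a dominated splitting $E^s\oplus E^c$ with $E^s$ uniformly contracted and $\dim E^c=1$. The class contains periodic orbits whose exponent along $E^c$ is arbitrarily close to $0$. It also contains two distinct points on the same strong stable manifold $W^{ss}$, tangent to $E^s$.
\end{enumerate}
\end{theorem}

For the equality of the indices in (2) see also \cite{ABCDW}. The last assertion of (3) is obtained in \cite{CP} by combining the center manifold theorem of \cite{BC2} with the hyperbolicity of extremal bundles.

\subsection{The connecting lemma}
We use Hayashi's lemma \cite{H} in the uniform version of \cite{W1}. The last sentence of the statement is part of the usual construction; see \cite{C1}. If $B$ is a ball, $B/L$ is the concentric ball with radius divided by $L$.

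\begin{theorem}\label{hayashi}
Given a neighborhood $\cU$ of $f$, there are $L>1$, $N\ge1$ and a neighborhood $\cU'$ of $f$ with the following property. Let $g\in\cU'$, and let $B$ be a sufficiently small closed ball, disjoint from $g(B),\dots,g^N(B)$. Let $x_1,x_2$ be points outside $\Delta=B\cup\dots\cup g^N(B)$. Suppose that a segment of the forward orbit of $x_1$ and a segment of the backward orbit of $x_2$ end in $B/L$. Then there is $g'\in\cU$, equal to $g$ outside $B\cup\dots\cup g^{N-1}(B)$, which has an orbit segment from $x_1$ to $x_2$. The points of this segment outside $\Delta$ belong to the two given segments.
\end{theorem}

\subsection{Central perturbations}\label{central}
Let $\Lambda$ be a compact invariant set with a dominated splitting, one of whose bundles $E^c$ is a line. Let $\pi^c$ be the projection onto $E^c$ along the other bundles, extended continuously to a neighborhood. A diffeomorphism $\Psi$ is \emph{$\varepsilon$-central} if it is supported within distance $\varepsilon$ of $\Lambda$, moves points by less than $\varepsilon$, and has at each point a derivative $\varepsilon$-close to $I+b\pi^c$. The number $b$ depends on the point, and $|b|\le 1/2$.

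Since $Df$ commutes with $\pi^c$ over $\Lambda$, uniform continuity gives the following.

\begin{lemma}\label{spread}
Given $n$ and $\varepsilon$, there is $\varepsilon'$ such that if $\Psi$ is $\varepsilon'$-central, then $f^j\Psi f^{-j}$ is $\varepsilon$-central for $|j|\le n$, with the same numbers $b$ at corresponding points.
\end{lemma}

\section{Forbidden configurations}\label{forbidden}

Until the end of Section \ref{returns}, $f\in\cO$ is generic and $H$ is a non-hyperbolic homoclinic class. We look for a contradiction. Replacing $f$ by $f^{-1}$ if necessary, we are in case (3) of Theorem \ref{structure}, so that $T_HM=E^s\oplus E^c\oplus E^{cu}$.

Choose a continuous adapted metric \cite{G1} for which the three bundles are orthogonal. Write $m(\cdot)$ for the conorm, $\nu=\|Df|_{E^{cs}}\|$ and $\mu=m(Df|_{E^{cu}})$. For some $\theta<1$ we have at every point of $H$
\begin{equation}\label{dom}
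\|Df|_{E^s}\|\le\theta\min\{1,\,m(Df|_{E^c\oplus E^{cu}})\},\qquad \nu\le\theta^4\mu .
\end{equation}
Near a point of $H$ we use linear coordinates $v=(v^s,v^c,v^u)\in E^s\oplus E^c\oplus E^{cu}$, through the exponential map of a fixed smooth metric. We call $v^c$ the \emph{height}. A vector is \emph{$c$-stable} if $|v^c|,|v^u|\le c|v^s|$.

Fix neighborhoods $U$ of $H$ and $\cU$ of $f$ such that the splitting persists, for all $g\in\cU$, over the orbits that stay in $U$. Fix a small $\delta>0$. We may assume that every perturbation of size $O(\delta)$ of an element of $\cU$ lies in $\cO$. Let $P\subset H$ be a periodic orbit with center exponent in $(-\delta,0)$. The set $\cH$ of its transverse homoclinic points is dense in $H$.

We only consider diffeomorphisms $g$ that coincide with $f$ near $P$. A \emph{homoclinic point of $g$} will mean a point of $W^s_g(P)\cap W^u_g(P)\setminus P$ whose orbit stays in $U$. It is transverse, by domination.

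\begin{lemma}\label{double}
Let $a$ be a homoclinic point of $g\in\cU$, and let $\Gamma$ be the closure of its orbit. Then $W^{ss}_g(a)\cap W^u_g(P)\subset\Gamma$.
\end{lemma}

\begin{proof}
Let $z\notin\Gamma$ be in the intersection. After iteration, $z\in W^{ss}_{loc}(a)$. There are periodic points $q_j\to a$ whose orbits converge to the hyperbolic set $\Gamma$, are homoclinically related to $P$ by orbits near $\Gamma$, and spend a proportion of time tending to $1$ near $P$. For large $j$ their center exponent lies in $(-2\delta,0)$.

Take $z_j\in W^{ss}_{loc}(q_j)$ with $z_j\to z$. A small ball around $z$ misses $\Gamma$, the other iterates of $z$ and, for large $j$, the positive iterates of $z_j$. Compose $g$ with a diffeomorphism supported in this ball, $C^1$-close to the identity, that sends $z$ to $z_j$. Now $W^u(P)$ meets $W^{ss}(q_j)$, and $W^u(q_j)$ still meets $W^s(P)$.

Multiply the derivative along the orbit of $q_j$, in the direction $E^c$, by a factor growing from $1$ to $e^{3\delta}$. As $\delta$ is small, the strong stable and strong unstable spaces persist along this path. Gourmelon's version of Franks' lemma \cite{G2} realizes the end of such a path by a perturbation of size $O(\delta)$, supported in an arbitrarily small neighborhood of the orbit, that preserves the corresponding local strong manifolds outside this neighborhood. The two intersections persist and the index of $q_j$ changes. This is a heterodimensional cycle, which is impossible in $\cO$.
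\end{proof}

\begin{lemma}\label{ball}
There are $L_0$, $N_0$ and a neighborhood $\cU_1$ of $f$ with the following property. Let $a$ be a homoclinic point of $g\in\cU_1$. Let $B$ be a small closed ball, disjoint from its first $N_0$ iterates and from the closure of the orbit of $a$. Then $B/L_0$ does not meet both $W^u_g(P)$ and $W^{ss}_g(a)$.
\end{lemma}

\begin{proof}
Otherwise apply Theorem \ref{hayashi} to a remote backward iterate $x_1$ of the point in $W^u_g(P)$ and a remote forward iterate $x_2$ of the point in $W^{ss}_g(a)$. The perturbation is supported away from the closure of the orbit of $a$, from the past of $x_1$ and from the future of $x_2$. It produces a point that contradicts Lemma \ref{double}.
\end{proof}

In the center direction a small margin can replace the large ratio $L_0$.

\begin{lemma}\label{box}
There are $K$ and $N_1$ such that the following holds for small $t$. In the coordinates at a point of $H$, consider a box
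\[
\mathfrak B=\{|v^s|\le Kt,\ |v^u|\le Kt,\ v^c\in J\},
\]
where $J\ni0$ is a closed interval of length between $t/2$ and $2t$. Suppose that $\mathfrak B$ is disjoint from its first $N_1$ iterates and from the closure of the orbit of some $a\in\cH$. Then the core
\[
\{v\in\mathfrak B:\ |v^s|,|v^u|\le t/K,\ \dist(v^c,\partial J)\ge t/10\}
\]
does not meet both $W^u(P)$ and $W^{ss}(a)$.
\end{lemma}

\begin{proof}
Fix a vector field compactly supported in $(0,1)$ whose time-one map sends $[1/20,19/20]$ within $1/(100L_0)$ of $1/2$. Rescale it to $J$, and multiply it by a fixed cutoff function of $(v^s,v^u)/(Kt)$ equal to $1$ near $0$. We obtain a flow $\Phi_\tau$ supported in $\mathfrak B$.

Let $n\geq N_0$ and $N_1=2n+1$. Define $h=f^j\Phi_{1-|j|/n}f^{-j}$ on $f^j(\mathfrak B)$ for $|j|\le n$, and $h=\mathrm{id}$ elsewhere. On each of these sets $g=hfh^{-1}$ equals $f$ or $f\circ f^j\Phi_{\pm1/n}f^{-j}$. The derivative of $\Phi_{\pm1/n}$ is $I+b\pi^c+O(1/K)+o(1)$ as $t\to0$, with $b=O(1/n)$. Choose $n$ large, then $K\ge100L_0$ large. For small $t$, Lemma \ref{spread} gives $g\in\cU_1$.

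The conjugacy $h$ fixes the orbit of $a$ and preserves each $f^j(\mathfrak B)$. It sends the core into $B/L_0$, where $B\subset\mathfrak B$ is the ball of radius $t/5$ at the center of the box. Apply Lemma \ref{ball} to $g$.
\end{proof}

The next lemma shows that the returns of the future can be removed, provided that the past does not return.

\begin{lemma}\label{thin}
There are $c_*>0$, $L$ and $N_2$ with the following property. Let $a\in\cH$, and let $w\ne a$ be a point such that $w-a$ is $c_*$-stable and $s=|w-a|$ is small. Suppose that $B=\overline B(a,Ls)$ is disjoint from its first $N_2$ iterates, from $P$ and from $\{f^{-j}(a):j\ge1\}$. Then there is a diffeomorphism $g$, equal to $f$ outside $B\cup\dots\cup f^{N_2}(B)$, such that $W^u_g(P)$ does not meet $B(w,c_*s)$.
\end{lemma}

\begin{proof}
Let $c_*=1/(10L_0)$. Choose a neighborhood $\cU_2\subset\cU_1$ of $f$ so small that, for $g\in\cU_2$, the local strong stable manifolds of orbits close to $H$ have slope at most $c_*$. Let $L/2$ and $N$ be the constants of Theorem \ref{hayashi} for $\cU_2$, and let $N_2=N+N_0+1$.

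Let $\zeta$ be the last point of the forward orbit of $a$ in $\overline B(a,2s)$. Connect $x_1=f^{-1}(a)$ to a remote forward iterate $x_2$ of $\zeta$, using the segments from $x_1$ to $a$ and from $\zeta$ to $x_2$. We obtain $g\in\cU_2$ for which $a$ is a homoclinic point. The points of its new orbit that lie in $f^{-1}(B)$ belong to these two segments or to the future of $x_2$. Hence $a$ is the only point of the new orbit in $\overline B(a,2s)$.

The ball $\overline B(w,s/2)$ therefore misses the closure of this orbit. It is disjoint from its first $N_0$ iterates under $g$, because $g$ and $f$ act in the same way on the sets $f^j(B)$. Finally, $W^{ss}_g(a)$ passes within $3c_*s$ of $w$. The conclusion follows from Lemma \ref{ball}.
\end{proof}

\section{A minimal pair}\label{pair}

\subsection{Constants}
We choose the remaining constants in the following order.
\begin{itemize}
\item Put $c_3=c_*/20$, and take $k$ with $c_3\theta^{-k}>10L$.
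\item Take $c_2<c_3/10$ such that $Df^k$ sends $20c_2$-stable vectors to $(c_*/2)$-stable vectors.
\item Put $c_1=c_2/(100L_0)$ and $c_0=c_1/(1000K)$.
\item The proof takes place at a scale $r$. We use lengths $r\ll\rho\ll R\ll R'$ that are large constant multiples of $r$, each chosen after the previous one.
\item Take a large integer $\ell_0$, larger in particular than $N_1$, $k+N_2$ and the period of $P$.
\item Take trapped plaques of very small diameter $\eta$.
\end{itemize}
Finally we let $r\to0$; the notation $o(r)$ refers to this limit. The letter $C$ denotes constants that do not depend on $\ell_0$, $\eta$ or $r$.

\subsection{Ages}
For $a\in\cH$, trapping gives $W^{cs}_a\subset W^s(P)$ and $W^{cu}_a\subset W^u(P)$. So an intersection point of $W^{cu}_a$ and $W^{cs}_b$, with $a,b\in\cH$, belongs to $\cH\cup P$. If $a$ and $b$ are close there is exactly one such point.

Fix a small closed neighborhood $N_P$ of $P$. The \emph{age} $n^-(\zeta)$ of $\zeta\in W^u(P)$ is the least $n\ge0$ such that $f^{-j}(\zeta)\in N_P$ for all $j\ge n$. We have $n^-(f^{-j}\zeta)=\max(n^-(\zeta)-j,0)$. By trapping there is $C_0$, depending only on $P$ and $N_P$, such that
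\begin{equation}\label{age}
|n^-(\zeta)-n^-(a)|\le C_0\qquad\text{for }a\in\cH,\ \zeta\in W^{cu}_a .
\end{equation}
The function $n^+$ on $W^s(P)$ is defined symmetrically.

\subsection{Choice of the pair}
For close points $a,b\in\cH$, write $b-a=(v^s,v^c,v^u)$ and put
\[
s(a,b)=|v^s|,\qquad \delta(a,b)=\max(|v^c|,|v^u|).
\]
Let $K_1=4\max\|Df^{\pm1}\|$. Let $\varphi$ be the function equal to $1$ on $[1,K_1]$, to $0$ outside $[1/2,2K_1]$, and affine on the two remaining intervals. Given a small $r_0$, call $(a,b)$ \emph{admissible} if
\[
\delta(a,b)<c_0r_0\,\varphi(s(a,b)/r_0).
\]
Admissible pairs exist. Indeed, iterate the two points given by Theorem \ref{structure}(3) until their distance is in the middle of $[r_0,K_1r_0]$, and approximate them by points of $\cH$. Let $n_*$ be the least value of $n^-(a)+n^-(b)$ over all admissible pairs.

\begin{lemma}\label{choice}
There are $a_0,b_0\in\cH$ with $b_0\in W^{cs}_{a_0}$, and a number $t$, such that $r=s(a_0,b_0)$ and $t$ are comparable to $r_0$, $t\le3c_0r$, and:
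\begin{enumerate}
\item $\delta(a_0,b_0)\le1.01t$ and $n^-(a_0)+n^-(b_0)\le n_*+C$;
\item every pair with $|s(a,b)-r|\le5Kt$ and $\delta(a,b)\le0.95t$ is admissible;
\item $B(a_0,10R')$ is disjoint from its first $\ell_0$ iterates.
\end{enumerate}
\end{lemma}

\begin{proof}
Take an admissible pair $(a,b)$ realizing $n_*$, and let $\varphi_0>0$ be a small constant. If $\varphi(s(a,b)/r_0)\ge\varphi_0$, put $t=c_0r_0\varphi(s(a,b)/r_0)$. Otherwise iterate the pair a bounded number of times, forward or backward, until $s\in[r_0,K_1r_0]$, and put $t=c_0r_0$. In the second case the new pair has $\delta\le C\varphi_0t+o(r_0)\le t$. In both cases (1) holds, and so does (2), since $\varphi$ is $2$-Lipschitz and $c_0K$ is small.

If $B(a,20R')$ is disjoint from its first $\ell_0$ iterates, put $a_0=a$. Suppose it is not. The periodic points of period at most $\ell_0$ are hyperbolic and finite in number, so $a$ is within $K_2r_0$ of one of them, $q\in H$, with $K_2$ independent of $r_0$. The class $H$ is the non-trivial homoclinic class of $q$, and $W^u_{loc}(q)$ is tangent to $E^{cu}$. Hence, for any $K_3$, the set $H\cap W^u_{loc}(q)$ has a point whose distance to $q$ is at least $K_3r_0$ and is $O(K_3r_0)$. Take $K_3\gg K_2$, approximate this point by $\zeta\in\cH$, and put $a_0=W^{cu}_a\cap W^{cs}_\zeta$. Then (3) holds.

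In both situations put $b_0=W^{cu}_b\cap W^{cs}_{a_0}$. At this scale the plaques have slope $o(1)$. So these replacements increase $\delta$ by at most $o(r_0)$, change $s$ by $o(r_0)$, and change the ages by at most $C_0$.
\end{proof}

Let $\bB=B(a_0,R')$. An orbit needs more than $\ell_0$ iterates to return to $\bB$.

\begin{lemma}\label{drop}
If $\zeta\in W^u(P)$, $j\ge1$, and both $\zeta$ and $f^{-j}(\zeta)$ lie in $\bB$, then $n^-(f^{-j}\zeta)\le n^-(\zeta)-\ell_0/2$. The symmetric statement holds for $n^+$.
\end{lemma}

\begin{proof}
As $j>\ell_0$, this is clear if $n^-(\zeta)\ge\ell_0/2$. Otherwise $f^{-j}(\zeta)\in W^u_{loc}(P)$, and both points lie in a fixed compact part of $W^u(P)$. For small $r$ they are close inside $W^u(P)$. So $\zeta$ is in the local unstable manifold too, and $\dist(f^{-j}\zeta,P)\le\dist(\zeta,P)/2$. It follows that $\dist(\zeta,P)\le4R'$, against Lemma \ref{choice}(3).
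\end{proof}

\subsection{Product coordinates}
We use the coordinates at $a_0$. For $\zeta\in\cH\cap B(a_0,3R)$, the \emph{$u$-piece} and the \emph{$s$-piece} of $\zeta$ are $W^{cu}_\zeta\cap\bB$ and $W^{cs}_\zeta\cap\bB$. They are graphs of slope $o(1)$, and open subsets of $W^u(P)$ and $W^s(P)$. Hence two pieces of the same kind are disjoint or equal. Let $\gamma_*$ and $\pi_*$ be the $u$-piece and the $s$-piece of $a_0$. Define
\[
\pos(\zeta)=W^{cu}_\zeta\cap\pi_*,\qquad u(\zeta)=v^u(W^{cs}_\zeta\cap\gamma_*).
\]
Then $\pos$ depends only on the $u$-piece, and $u$ only on the $s$-piece. Up to $o(r)$, they record $(v^s,v^c)$ and $v^u$. Put
\[
\cQ=\{\zeta\in\cH\cap B(a_0,3R):\ |\pos(\zeta)-a_0|\le R,\ |u(\zeta)|\le R\}.
\]
From now on, pieces are pieces of points of $\cQ$. A $u$-piece and an $s$-piece meet at one point, which belongs to $\cQ$. Finally, let
\[
Z_1=B(a_0,c_1r)\cup B(b_0,c_1r).
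\]

\subsection{Removing the past}
Minimality of the pair takes care of the past returns, once the future ones are absent.

\begin{proposition}\label{past}
Let $\pi$ be an $s$-piece with $|u(\pi)|\le R/4$. Then some point of $\pi\cap\cQ$ has a positive iterate $\zeta\in\cQ$ with $\pos(\zeta)\in Z_1$ and $|u(\zeta)-u(\pi)|\le r$.
\end{proposition}

\begin{proof}
Suppose not. Let $a$ and $b$ be the points of $\pi$ on the $u$-pieces of $a_0$ and $b_0$. Let $X$ be the set of points of $\pi\cap\cQ$ that differ from $a$ by at most $2Kt$ in $v^s$ and by at most $0.2t$ in height. Define $Y$ in the same way from $b$. Let $\omega$ be a point of least age in $X\cup Y$. The argument is symmetric in $a$ and $b$, so assume $\omega\in X$.

Measure heights from $a$, oriented so that $b$ has height $d\ge0$. Then $d\le1.02t$. Let $\mathfrak B$ be the box of Lemma \ref{box} around $b$ whose heights fill the interval
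\[
J=[-0.35t,\ \max(d,0.2t)+0.15t].
\]
Its core contains $b\in W^u(P)$. It also meets $W^{ss}(\omega)$, because over distances $O(r)$ the height and $v^u$ vary by $o(r)$ along this manifold. The box misses $P$, $\omega$ and, by assumption, the future of $\omega$. By Lemma \ref{box} it must contain a point $f^{-j}(\omega)$ with $j\ge1$.

Let $b'$ be the point of $\pi$ on the $u$-piece of $f^{-j}(\omega)$. Its coordinates $v^s$, $v^c$ are those of $f^{-j}(\omega)$ up to $o(r)$. By Lemma \ref{drop} and \eqref{age},
\[
n^-(b')\le n^-(\omega)-\ell_0/2+C_0<n^-(\omega)\le n^-(b).
\]
In particular $n^-(a)+n^-(b')\le n_*+C-\ell_0/2<n_*$, and $(a,b')$ is not admissible. By Lemma \ref{choice}(2), the height of $b'$ exceeds $0.94t$ in absolute value. Being in $J$ up to $o(r)$, it is then within $0.2t$ of $d$. So $b'\in Y$, which contradicts the choice of $\omega$.
\end{proof}

\section{Returns and the proof of Theorem \ref{homoclinic}}\label{returns}

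\subsection{Initial and final pieces}
Let $B_0=\overline B(a_0,\rho/2)$. A $u$-piece is \emph{initial} if none of its points has a negative iterate in $\cQ\cup B_0$. An $s$-piece is \emph{final} if none of its points has a positive iterate in $\cQ$. Let $n_0^\pm$ be the minimum of $n^\pm$ on $\cQ$.

If $\zeta\in\cQ$ and $n^-(\zeta)\le n_0^-+2C_0$, then the $u$-piece of $\zeta$ is initial. Indeed, a negative iterate of one of its points that lies in $\bB$ has age at most $n_0^-+3C_0-\ell_0/2$, by Lemma \ref{drop}. So it is not in $\cQ$. If it were in $B_0$, then by trapping it would lie well inside a plaque of a point of $\cH$. This plaque would cross $\pi_*$ at a point of $\cQ$ of age less than $n_0^-$, which is impossible.

In the same way, if $\zeta\in\cQ$ and $n^+(\zeta)\le n_0^++2C_0$, then the $s$-piece of $\zeta$ is final. By Proposition \ref{past},
\begin{equation}\label{final}
\text{every final piece }\pi\text{ satisfies }|u(\pi)|>R/4 .
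\end{equation}
Let $\gamma_0$ be the $u$-piece of a point of $\cQ$ realizing $n_0^-$, and let $\pi_0$ be the $s$-piece of a point realizing $n_0^+$.

\subsection{Two kinds of returns}
For an orbit segment $\zeta,\dots,f^\ell(\zeta)$ in $H$, let $\nu_\ell$ and $\mu_\ell$ be the products of $\nu$ and $\mu$ along it. We call the segment \emph{contracting} if $\nu_\ell\le\theta^{2\ell}$, and \emph{expanding} otherwise. In the second case $\mu_\ell\ge\theta^{-2\ell}$, by \eqref{dom}.

As $\eta$ is small, the following estimates hold for orbits that stay $10\eta$-close to the segment. Distances inside center-stable plaques are multiplied by at most $\theta^{-\ell/2}\nu_\ell$. The difference between two orbits, if it starts in a narrow cone around $E^{cu}$, is multiplied by at least $\theta^{\ell/2}\mu_\ell$. The symmetric estimates hold for $f^{-1}$.

\begin{lemma}\label{cut}
Suppose that $\zeta$ and $f^\ell(\zeta)$ belong to $\cQ$, with $\ell\ge1$.
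\begin{enumerate}
\item If the segment is expanding and $e=W^{cu}_{f^\ell(\zeta)}\cap\pi_0$, then
\[
|u(f^{-\ell}e)-u(\zeta)|\le CR\theta^\ell .
\]
\item If the segment is contracting and $e=W^{cs}_\zeta\cap\gamma_0$, then
\[
|\pos(f^\ell e)-\pos(f^\ell\zeta)|\le CR\theta^\ell .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), the point $\zeta'=f^{-\ell}(e)$ is within $CR\theta^\ell$ of $\zeta$. Let $\xi$ and $\xi'$ be the points of $\gamma_*$ on the $s$-pieces of $\zeta$ and $\zeta'$. By trapping, their orbits stay $3\eta$-close to the segment. The distances from $f^\ell(\xi)$ to $f^\ell(\zeta)$ and from $f^\ell(\xi')$ to $e$ are at most $CR\theta^{-\ell/2}\nu_\ell$. Also $|e-f^\ell(\zeta)|\le CR$. Since $\xi'-\xi$ is almost tangent to $E^{cu}$,
\[
|\xi'-\xi|\le CR\,\frac{1+\theta^{-\ell/2}\nu_\ell}{\theta^{\ell/2}\mu_\ell}\le CR\theta^\ell .
\]
Case (2) is the same argument for $f^{-1}$.
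\end{proof}

\subsection{The alternative}
Let $\rho'\in\{\rho,2\rho\}$. A $u$-piece $\gamma$ is \emph{$\rho'$-light} if it has the following two properties.
\begin{enumerate}
\item[(L1)] If $w\in\gamma\cap\cQ$ and $|u(w)|\le R/8$, then at most one negative iterate of $w$ lies in $\{\zeta\in\cQ:|u(\zeta)|<\rho'\}$, and it lies on an initial piece.
\item[(L2)] If a diffeomorphism $g$ equals $f$ outside $\bigcup_{j=0}^{k+N_2}f^j(B_0)$, then $W^u_g(P)$ passes within $CR\theta^{\ell_0}$ of the point $\gamma\cap\pi_*$.
\end{enumerate}
Initial pieces are light, and $2\rho$-light pieces are $\rho$-light.

\begin{proposition}\label{alternative}
Let $Z\subset B(a_0,3r)$ and $\rho'\in\{\rho,2\rho\}$. One of the following holds.
\begin{enumerate}
\item[(a)] There is an $s$-piece $\pi$ with $|u(\pi)|\le\rho'+r$ such that no point of $\pi\cap\cQ$ has a positive iterate in $T=\{\zeta\in\cQ:|u(\zeta)|\le R/8,\ \pos(\zeta)\in Z\}$.
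\item[(b)] There is a $\rho'$-light piece $\gamma$ with $\dist(\pos(\gamma),Z)\le c_1r$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $e_j=\theta^{j/2}r$ and
\begin{align*}
S_j&=\{\zeta\in\cQ:|u(\zeta)|<\rho'+e_j\},\\
T_j&=\{\zeta\in\cQ:|u(\zeta)|\le R/8,\ \dist(\pos(\zeta),Z)<e_j\}.
\end{align*}
If $f^j(S_j)\cap T_j=\emptyset$ for all $j\ge1$, then $\pi_*$ satisfies (a). Otherwise let $\ell$ be the least $j\geq1$ for which this intersection is not empty, and take $\zeta\in S_\ell$ with $f^\ell(\zeta)\in T_\ell$. We have $\ell>\ell_0$. As $\ell_0$ is large,
\begin{equation}\label{slack}
e_\ell+CR\theta^j<e_j\qquad\text{for }\ell_0\le j<\ell .
\end{equation}

\emph{The segment is expanding.} Let $e$ be as in Lemma \ref{cut}(1), and let $\pi$ be the $s$-piece of $f^{-\ell}(e)$. Take $\omega\in\pi\cap\cQ$. By \eqref{slack}, $\omega\in S_j$ for all $j<\ell$, so $f^j(\omega)\notin T$ for $1\le j<\ell$. Next, $f^\ell(\omega)\in W^{cs}_e$, and therefore $n^+(f^j\omega)\le n_0^++2C_0$ for $j\ge\ell$. If such an iterate is in $\cQ$, it lies on a final piece, and by \eqref{final} it is not in $T$. Thus (a) holds.

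\emph{The segment is contracting.} Let $e$ be as in Lemma \ref{cut}(2), and let $\gamma$ be the $u$-piece of $f^\ell(e)$. Then
\begin{equation}\label{close}
\dist(\pos(\gamma),Z)\le e_\ell+CR\theta^\ell\le c_1r .
\end{equation}
Take $w$ as in (L1). By \eqref{slack}, $w\in T_j$ for all $j<\ell$, so $f^{-j}(w)\notin S_j$ for $1\le j<\ell$. Next, $f^{-\ell}(w)\in W^{cu}_e$, and therefore $n^-(f^{-j}w)\le n_0^-+2C_0$ for $j\ge\ell$. If such an iterate is in $\cQ$, it lies on an initial piece. This proves (L1).

For (L2), let $w=\gamma\cap\pi_*$. If the past of $w$ avoids $B_0$, then $w\in W^u_g(P)$. Otherwise there is exactly one $\ell'\ge\ell$ with $\beta=f^{-\ell'}(w)\in B_0$, and the $u$-piece $\gamma_\beta$ of $\beta$ is initial. In particular $\gamma_\beta\subset W^u_g(P)$.

Put $N=k+N_2+1$. The restriction $G$ of $f^{-N}g^N$ to $\bB$ is a homeomorphism equal to the identity outside $B_0$. By a degree argument, $G(\gamma_\beta)$ meets $W^{cs}_\beta$ at a point $\xi\in B_0$. Then $f^N(\xi)\in W^u_g(P)$. We shall prove that
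\begin{equation}\label{feed}
|f^{\ell'}(\xi)-w|\le CR\theta^\ell,\qquad f^i(\xi)\notin B_0\quad\text{for }0<i<\ell' .
\end{equation}
This gives $f^{\ell'}(\xi)\in W^u_g(P)$, and hence (L2).

Consider first the times $0\le i\le\ell'-\ell$. The ages of the points $f^i(\beta)$ lie between $n_0^-$ and $n_0^-+2C_0$. So, apart from at most $2C_0$ steps, this part of the orbit stays in $N_P$, where center-stable plaques are contracted. Thus $|f^i(\xi)-f^i(\beta)|\le CR$, with $C$ depending only on $f$, $P$ and $N_P$. If $f^i(\xi)\in B_0$ with $i>0$, then $f^i(\beta)\in\bB$, since $R'\gg R$. Lemma \ref{drop} would give $n^-(\beta)<n_0^-$, which is false.

The last $\ell$ iterates follow the contracting segment of $\zeta$. This proves the first part of \eqref{feed}. Suppose that $f^i(\xi)\in B_0$ with $i=\ell'-j$ and $0<j<\ell$. Then $j>\ell_0$. Split the segment of $\zeta$ into a first part of length $\ell-j$ and a second part of length $j$. At least one of them is contracting. Fix $\ell_1$, independent of $\ell_0$, such that $CR\theta^{\ell_1}<\rho/10$ for the constant $C$ above.

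If the first part is contracting and $\ell-j\ge\ell_1$, then $f^i(\beta)$ is within $\rho/10$ of $B_0$. So it belongs to $S_j$, and its $j$-th iterate $w$ belongs to $T_j$. This contradicts the minimality of $\ell$.

In the remaining cases, the product of $\nu$ along the second part is at most $C\theta^{2j}$. The plaque $W^{cs}_{f^i(\beta)}$ contains $f^i(\xi)$ well inside it, so it crosses $\gamma_*$ at a point $\xi'\in S_j$. The point $f^j(\xi')$ lies on $W^{cs}_w$, within $CR\theta^j$ of $f^{\ell'}(\xi)$. So it lies on $\pi_*$, within $CR\theta^j$ of $w$. By \eqref{slack} and \eqref{close} it belongs to $T_j$, and again minimality is contradicted. This proves \eqref{feed}, and (b) holds.
\end{proof}

\begin{proposition}\label{twolight}
There are no two $\rho$-light pieces whose positions are within $2c_2r$ of $a_0$ and of $b_0$ respectively.
\end{proposition}

\begin{proof}
Suppose there are, and let $a$ and $w$ be their intersections with $\pi_*$. The vector $w-a$ is $10c_2$-stable and has length close to $r$. So $f^k(w)-f^k(a)$ is $c_*$-stable. Let $s$ be its length and $B=\overline B(f^k(a),Ls)$. We have $f^{-k}(B)\subset B(a,C_1r)$, with $C_1$ depending only on $f$, $k$ and $L$. We choose $\rho\ge100L(C_1+2)r$.

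Suppose first that the past of $a$ avoids $f^{-k}(B)$. Then Lemma \ref{thin} applies to $f^k(a)$ and $f^k(w)$. It gives a diffeomorphism $g$, equal to $f$ outside $\bigcup_{j=k}^{k+N_2}f^j(B_0)$, such that $W^u_g(P)$ misses $B(f^k(w),c_*s)$. By (L2), $W^u_g(P)$ passes within $CR\theta^{\ell_0}$ of $w$. Iterating $k$ times we get a contradiction, since $\ell_0$ is large.

Suppose now that a negative iterate $\beta$ of $a$ lies in $f^{-k}(B)$. By (L1) it lies on an initial piece, so its past avoids $B_0$. The components of $\beta-a$ along $E^c$ and $E^{cu}$ are smaller than $c_3r$. Otherwise \eqref{dom} and the choice of $k$ would put $f^k(\beta)$ outside $B$. One of the points $a$, $w$, call it $w'$, differs from $\beta$ by at least $r/3$ in the coordinate $v^s$. Then $w'-\beta$ is $c_*$-stable, and its length is between $r/3$ and $(C_1+2)r$. Lemma \ref{thin} applies to $\beta$ and $w'$, with a ball contained in $B_0$. Its conclusion contradicts (L2) for the piece of $w'$.
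\end{proof}

\subsection{End of the proof of Theorem \ref{homoclinic}}
Apply Proposition \ref{alternative} to $Z_1$, with $\rho'=2\rho$. Case (a) is excluded by Proposition \ref{past}. So there is a $2\rho$-light piece $\gamma$ whose position is within $2c_1r$ of $a_0$ or of $b_0$. Call this point $b_1$, and call the other one $a_1$.

Apply Proposition \ref{alternative} again, to $Z=B(a_1,c_2r)$ with $\rho'=\rho$. Now case (b) is excluded by Proposition \ref{twolight}, and we get an $s$-piece $\pi$ as in (a). Let
\[
\omega=\gamma\cap\pi,\qquad w=W^{cu}_{a_1}\cap\pi,\qquad B=\overline B(w,c_2r/2).
\]
The ball $B$ contains no positive iterate of $\omega$, by (a). It contains no negative iterate either. Such an iterate would lie on an initial piece, by (L1), and this piece together with $\gamma$ would contradict Proposition \ref{twolight}. Clearly $B$ misses $\omega$ and $P$.

On the other hand $w\in W^u(P)$, and $W^{ss}(\omega)$ passes within $4c_1r<c_2r/(2L_0)$ of $w$. This contradicts Lemma \ref{ball}, and Theorem \ref{homoclinic} is proved. \qed

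\section{Neutral center and the proof of Theorem \ref{aperiodic}}\label{neutral}

The notation of the three previous sections is no longer in force. We shall cover the base of a tower by tiny lenses, and push each lens along the center onto its top. The push contracts the center, except in a thin layer along the bottom, where it expands. The bottoms will be chosen to avoid the forward images of the tops. Then an orbit that is contracted once is never expanded again.

\subsection{Towers and charts}
Let $d=\dim M$, $D=d+1$ and $m=3D^2$. A constant $\kappa\in(0,1)$, depending only on $d$, will be fixed in Subsection \ref{tops}. Put
\[
a_i=\frac{\kappa}{20(10D)^{i-1}}\quad(1\le i\le m),\qquad \eta=\frac{a_m}{30D},\qquad Q=\frac{32}\eta,\qquad \theta=\frac{\eta}{64m}.
\]
Give $E^s$ and $E^u$ norms for which $\|Df|_{E^s}\|$ and $\|Df^{-1}|_{E^u}\|$ are less than some $\lambda<1$. Choose $n$ so large that $\lambda^n$ is negligible compared with $\eta/(mD)$, and that $Q/(\theta n)$ is much smaller than the size of $\cU$. Put $N=mn$.

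The center exponents vanish, so $\frac1j\log\|Df^j|_{E^c}\|\to0$ uniformly on $A$. By averaging we get a norm on $E^c$ with $|\log\|Df|_{E^c}\||\le1/(10N)$.

We use Gutman's marker theorem \cite{Gu}, in the form stated in \cite{Sz}. If $f$ is an aperiodic homeomorphism of a compact metric space of dimension at most $d$, then for every $n'$ there is an open set $Z$ whose closure is disjoint from its first $n'-1$ iterates, and such that $Z,f(Z),\dots,f^{2Dn'-1}(Z)$ cover the space. Apply this to $A$, with $n'=Dn$. Cover $A$ by compact sets $Y_0,\dots,Y_d$ over which $E^c$ is trivial, and let
\[
Z'=\bigcup_{i=0}^d f^{in}(\overline Z\cap Y_i).
\]
The union is disjoint, so $E^c$ is trivial over $Z'$. The set $Z'$ is disjoint from its first $n-1$ iterates, and meets every orbit segment of length $N$ in $A$. Take open neighborhoods $O$ and $O'$ of $Z'$ in $M$, with $\overline O\subset O'$, such that $O'$ is disjoint from its first $n-1$ iterates and the continuous extension of $E^c$ is orientable on it.

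We now choose, in this order, a large number $K$, a small neighborhood $V$ of $A$, a smooth vector field $X$ very close on $O'\cap V$ to a unit section of $E^c$, and a small $\delta>0$. Below, $o(1)$ denotes errors that are as small as we wish once $K$ is fixed. Before choosing $\delta$, take a compact neighborhood $V_1$ of $\Lambda$ whose iterates of order $|j|\le N$ lie in the interior of $V\cap W$. Every segment of length $N$ of a sufficiently fine pseudo-orbit in $V_1$ meets $O$.

For $p\in O'\cap V$, define a chart by
\[
\psi_p(x,y,z)=X^{\delta z}\big(\exp_p(K\delta(x+y))\big),\qquad x\in E^u_p,\ y\in E^s_p,\ z\in\mathbb R,
\]
where $X^t$ is the flow of $X$. On bounded sets, changes of charts are $o(1)$-close in $C^1$ to affine isometries that respect the three factors and translate $z$. Between two charts, an iterate $f^k$ with $k\le N$ is $o(1)$-close to a linear map
\begin{equation}\label{linear}
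(x,y,z)\mapsto(A_kx,B_ky,c_kz),\qquad \|A_k^{-1}\|,\|B_k\|\le2\lambda^k,\quad \tfrac12\le|c_k|\le2 .
\end{equation}

Let $\mathcal N$ be a maximal subset of $\overline O\cap V_1$ that is $1$-separated in these charts. Every point of $\overline O\cap V_1$ is within distance $2$ of a point of $\mathcal N$. The number of points of $\mathcal N$ in a ball is bounded in terms of $d$ and the radius. In the chart of $p\in\mathcal N$, the \emph{lens} of $p$ is the region $b_p(y)\le z\le t_p(x)$, where
\[
t_p(x)=7+\omega_p-|x|,\qquad b_p(y)=-7+|y|+\beta_p(y).
\]
The number $\omega_p\in[0,1]$ and the Lipschitz function $\beta_p$, with $|\beta_p|\le1$, remain to be chosen. The lens is contained in $\{|x|+|y|\le16\}$ and has thickness at most $16$. We thicken its top and its bottom:
\begin{align*}
\cT_p&=\{|x|,|y|\le17,\ |z-t_p(x)|\le\eta\},\\
\cB_p&=\{|x|,|y|<17,\ |z-b_p(y)|<\eta\}.
\end{align*}
Let $\cT$ and $\cB$ be the unions of these sets over $p\in\mathcal N$. The first is compact and the second is open.

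\subsection{The tops}\label{tops}
Let $R=100D+200$, and extend the function $z-t_p(x)$ by the same formula to the ball of radius $R$ in the chart of $p$. We claim that, for $\kappa$ small in terms of $d$, the numbers $\omega_p$ can be chosen so that
\begin{equation}\label{gp}
\text{no point satisfies }|z-t_p(x)|\le\kappa\text{ for }D\text{ distinct points }p\in\mathcal N .
\end{equation}
Choose the $\omega_p$ independently and uniformly. Fix $D$ points whose balls meet. Cover the intersection by $O(\kappa^{-d})$ sets of diameter $\kappa$. The functions $z-t_p$ are uniformly Lipschitz, so \eqref{gp} fails for these $D$ points with probability $O(\kappa^{D-d})=O(\kappa)$. Each such event shares variables with a number of others bounded in terms of $d$. The Lov\'asz local lemma \cite{AS} proves the claim.

\subsection{The bottoms}

\begin{lemma}\label{avoid}
The functions $\beta_p$ can be chosen so that $f^k(\cT)\cap\overline{\cB}=\emptyset$ for $1\le k\le N$. Their Lipschitz constants are bounded independently of $K$ and $\delta$.
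\end{lemma}

\begin{proof}
Fix $p$, and consider the box $\{|x|,|y|\le17,\ |z|\le13\}$ in its chart. Let $k_1<k_2<\cdots$ be the times in $[1,N]$ at which $f^k(\cT)$ meets this box. At these times $f^{-k}(p)\in O'$. Hence $k_1\ge n$, $k_{i+1}-k_i\ge n$, and there are at most $m$ of them.

We construct $\beta_p(y)=\sum_i\phi_i(B_{k_i}^{-1}y)$ by induction, with $B_{k_i}$ as in \eqref{linear}. The function $\phi_i$ takes values in $[0,a_i]$ and is $a_i$-Lipschitz.

Fix $i$, and use the variable $y'=B_{k_i}^{-1}y$. Consider the points $q\in\mathcal N$ such that $f^{k_i}(\cT_q)$ meets the box. Let $y_q$ be the stable coordinate of $q$ in the chart of $f^{-k_i}(p)$. Let $h_q$ be $c_{k_i}$ times the height, in that chart, of the extended top of $q$ over $(x,y)=(0,y_q)$. The preimage of the box lies in $\{|x|\le35\lambda^n\}$. So the part of $f^{k_i}(\cT_q)$ inside the box is contained in the plate
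\begin{equation}\label{plate}
\{|y'-y_q|\le18,\ |z-h_q|\le3\eta\}.
\end{equation}
Let $w(y')=-7+|y|+\sum_{j<i}\phi_j(B_{k_j}^{-1}y)$ be the bottom constructed so far. Since $k_i-k_j\ge n$, its Lipschitz constant in $y'$ is $O(m\lambda^n)$. It therefore varies by less than $\eta$ on balls of radius $40D$.

Call $q$ \emph{dangerous} if $|h_q-w(y_q)|\le2a_i$. A ball of radius $40D$ contains fewer than $D$ points $y_q$ with $q$ dangerous. Otherwise $D$ of the numbers $h_q$ would differ by at most $5a_1=\kappa/4$, and \eqref{gp} would fail. Link two dangerous points when $|y_q-y_{q'}|\le40$. The resulting clusters have fewer than $D$ elements.

For each cluster we can thus choose $\tau\in[0,a_i]$ such that $|w(y_q)+\tau-h_q|\ge a_i/(2D)$ for all its members. Let $\phi_i$ be equal to $\tau$ within distance $18$ of the cluster, and decrease linearly with the distance to $0$ at distance $19$. Put $\phi_i=0$ away from all clusters.

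The later functions $\phi_j$ add up to at most $a_i/(9D)$. So on each plate \eqref{plate}, dangerous or not,
\[
|b_p-h_q|\ge \frac{a_i}{2D}-\frac{a_i}{9D}-\eta>4\eta .
\]
The plate is therefore disjoint from $\overline{\cB_p}$. The Lipschitz constant of $\beta_p$ is at most $\sum_ia_i\|B_{k_i}^{-1}\|$.
\end{proof}

\subsection{The perturbation}
Define on $M$
\[
\gamma_0=\max_{p\in\mathcal N}\ \big(\min\{t_p(x)-z,\ Q(z-b_p(y))\}\big)_+ ,
\]
where each term is computed in its own chart and vanishes outside its lens. Then $0\le\gamma_0\le16$, and $\gamma_0$ is positive near $\overline O\cap V_1$. In the charts it is Lipschitz, with a constant independent of $K$ and $\delta$. The derivative $\partial_z=\delta X$ is the same in all charts, and $\partial_z\gamma_0\in\{-1,0,Q\}$ almost everywhere.

Let $\gamma$ be a smoothing of $\gamma_0$ at a very small scale. We may assume that $\partial_z\gamma$ is, at each point, within $\theta/2$ of the convex hull of the values of $\partial_z\gamma_0$ nearby. For $0\le s\le1$ put
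\[
H_s(q)=X^{\delta s(1-\theta)\gamma(q)}(q),\qquad G=H_1,\qquad G'=1+(1-\theta)\partial_z\gamma .
\]
Since $\theta/2\le G'\le Q+2$, the maps $H_s$ are diffeomorphisms.

\begin{lemma}\label{cases}
\begin{enumerate}
\item If $q\notin\cB$, then $G'(q)\le1+\theta$, and either $G(q)=q$ or $G(q)\in\cT$. If moreover $q\in O\cap V_1$, then $G(q)\in\cT$ and $G'(q)\le2\theta$.
\item If $G(q)\notin\cT$, then $G'(q)\ge1-\theta$. If moreover $q\in O\cap V_1$, then $G'(q)\ge Q/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E$ be the set of points that lie in some lens $p$ and at which $\gamma_0=t_p-z$. The map $G$ sends the points very close to $E$ within $16\theta+\eta/2<\eta$ of a top, hence into $\cT$.

Near a point $q\notin\cB$ we have $Q(z-b_p)\ge16$ in every lens. So near $q$ the set $\{\gamma_0>0\}$ is contained in $E$, and $\partial_z\gamma_0=-1$ almost everywhere on it. This gives (1).

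If $G(q)\notin\cT$, there are no points of $E$ near $q$. So near $q$ we have $\partial_z\gamma_0=Q$ almost everywhere on $\{\gamma_0>0\}$. This gives (2).
\end{proof}

We spread $G$ along the tower. Let $\Psi_j=H_{(j+1)/n}H_{j/n}^{-1}$, and define
\[
g=f\circ f^j\Psi_jf^{-j}\quad\text{on }f^j(O'),\ 0\le j<n,\qquad g=f\quad\text{elsewhere}.
\]
We have $DH_s=I+s(1-\theta)(\partial_z\gamma)\pi^c+O(1/K)+o(1)$, with an implied constant independent of $K$ and $\delta$. Hence
\[
D\Psi_j=I+b\pi^c+O(1/K)+o(1),\qquad |b|=O\big(Q/(\theta n)\big),
\]
where the bound on $b$ has an absolute constant. By Lemma \ref{spread} and the order of our choices, $g\in\cU$. Moreover $g=f$ outside $W$, and $g\to f$ in the $C^0$ topology as $\delta\to0$.

The map $g$ is conjugate to $F=f\circ G$. The conjugacy is $f^jH_{j/n}G^{-1}f^{-j}$ on $f^j(O')$ for $1\le j<n$, and the identity elsewhere. Let $W_0$ be a closed neighborhood of $\Lambda$ in the interior of $V_1$. For small $\delta$, the $g$-orbits in $W_0$ correspond to $F$-orbits in $V_1$.

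Over these orbits $g$ has a partially hyperbolic splitting. The derivative $Dg$ preserves the extended splitting of $f$ up to errors as small as we wish. So, up to a factor as close to $1$ as we wish, the center derivative of $g$ along a passage through the tower is that of $f$ multiplied by $G'(q)$, where $q$ is the entry point.

\subsection{Hyperbolicity}
Let $\Lambda'$ be the maximal $F$-invariant subset of $V_1$. Suppose that $q\in\Lambda'$ and $G(q)\in\cT$. The following points of the orbit are $f(Gq),f^2(Gq),\dots$, up to and including the first one that is moved by $G$ or lies in $O$. This takes at most $N$ steps, so by Lemma \ref{avoid} none of these points is in $\overline\cB$. By Lemma \ref{cases}(1), $G$ sends the last one into $\cT$. By induction, no positive iterate of $q$ lies in $\overline\cB$.

Consider the closed set
\[
\mathcal C=\{q\in\Lambda':F^j(q)\notin\cB\text{ for }0\le j<N\}.
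\]
The orbit of a point of $\mathcal C$ visits $O$ before time $N$, and there $G$ sends it into $\cT$. Hence $F(\mathcal C)\subset\mathcal C$, and $F^N(\mathcal C)$ lies in the interior of $\mathcal C$ relative to $\Lambda'$. So the chain recurrent set of $F|_{\Lambda'}$ is the union of two disjoint compact invariant sets, one contained in $\mathcal C$ and the other disjoint from $\mathcal C$.

In $N$ steps an orbit visits $O$ at least once and $O'$ at most $m$ times. The center derivative of $f$ contributes a factor close to the interval $[e^{-1/10},e^{1/10}]$. On the first set, Lemma \ref{cases}(1) bounds the product of the factors $G'$ above by $2\theta(1+\theta)^m<1/4$. On the second set $G(q)$ never lies in $\cT$, and Lemma \ref{cases}(2) bounds this product below by $\frac Q2(1-\theta)^m>4$. So the center bundle of $g$ is uniformly contracted on the counterpart of the first set, and uniformly expanded on that of the second. Theorem \ref{aperiodic} is proved. \qed

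\section{Proof of Theorem \ref{main} and Corollary \ref{mme}}\label{conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
It is enough to approximate a generic $f\in\cO$ by diffeomorphisms with hyperbolic chain recurrent set. By Theorem \ref{homoclinic}, the homoclinic classes of $f$ are hyperbolic. Being chain recurrence classes, they are locally maximal and open in $\CR(f)$. So the union $A$ of the aperiodic classes is compact. If $A$ is empty we are done.

Partial hyperbolicity extends to the invariant sets near a given one. By Theorem \ref{structure}(1) and compactness, $A$ is a finite disjoint union of compact invariant sets, each partially hyperbolic with one-dimensional center. Every ergodic measure on $A$ has a zero exponent, which must be the center one. So Theorem \ref{aperiodic} applies to $A$. Given a neighborhood $\cU$ of $f$, let $V$ be the neighborhood of $A$ that it provides.

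Only finitely many homoclinic classes $H_1,\dots,H_l$ are not contained in $V$. The set $\Lambda=\CR(f)\setminus\bigcup H_i$ is compact and invariant. Choose a neighborhood $W$ of $\Lambda$ and isolating neighborhoods $U_i$ of the $H_i$, with disjoint closures, and so small that the image of each one stays away from the others.

Take $W_0\subset W$ and $g\in\cU$ as in Theorem \ref{aperiodic}, with $g$ so $C^0$-close to $f$ that $\CR(g)\subset W_0\cup\bigcup U_i$. On $U_i$ we have $g=f$, so $\CR(g)\cap U_i=H_i$. The rest of $\CR(g)$ is a compact invariant subset of $W_0$ on which $g$ is chain recurrent, and so it is hyperbolic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mme}]
The diffeomorphisms satisfying Axiom A and the no-cycle condition form an open set, which is dense in $\cO$ by Theorem \ref{main}. They are $\Omega$-stable. Each of their finitely many basic sets carries exactly one measure of maximal entropy for the restricted dynamics \cite{Bo}. The ergodic measures of maximal entropy are those of the basic sets of largest entropy.
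\end{proof}

\section{Questions and Remarks}\label{questions}

\subsection{Aperiodic classes}
Theorem \ref{aperiodic} does not show directly that a given diffeomorphism has no aperiodic class, since the size of the perturbation is fixed before the neighborhood $V$. The generic statement comes afterwards: hyperbolicity is open, so by Theorem \ref{main} an open and dense subset of $\cO$ has no aperiodic class.

\subsection{Higher regularity}
Both parts of the proof use the $C^1$ topology in an essential way. Besides the connecting lemma, our perturbations change the center derivative by a definite amount at an arbitrarily small scale. A neutral center can behave very differently under smoother perturbations: M. Tsujii and Z. Zhang \cite{TZ} found aperiodic partially hyperbolic diffeomorphisms that are stably transitive in a high regularity topology. The density conjecture in the $C^r$ topology, $r>1$, is not touched by our arguments.

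\subsection{Tangencies}
In dimension at least three, the known open sets of non-hyperbolic $C^1$ diffeomorphisms contain heterodimensional cycles densely. Bonatti and D\'{\i}az have conjectured that this is always so.

\begin{question}
Can homoclinic tangencies be removed from the statement of Theorem \ref{main}?
\end{question}

Corollary \ref{mme} reduces the $C^1$ version of the question of Newhouse and Young to the closure of the homoclinic bifurcations. The examples of \cite{RRTU} show that there one must allow several maximizing measures inside a single mixing class.

\begin{question}
Does a generic diffeomorphism of a closed manifold have only finitely many ergodic measures of maximal entropy?
\end{question}

\end{document}
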